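\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\sY}{\mathsf Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\TT}{\mathbb T}

\title[Stability without hyperbolicity]{Stability without hyperbolicity for smooth symplectomorphisms and Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every torus of even dimension at least four we construct a $C^r$-open set of symplectomorphisms ($r$ large) which are all topologically conjugate to one hyperbolic automorphism, have only hyperbolic periodic points, and are not Anosov. Hence the stability conjecture and Newhouse's dichotomy fail for smooth symplectomorphisms. We also obtain transitive Hamiltonian star systems with dense closed orbits which are $C^\infty$-structurally stable and not Anosov.
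\end{abstract}

\maketitle

\section{Introduction}

\subsection{Structural stability beyond the $C^1$ topology}

A diffeomorphism is $C^r$-\emph{structurally stable} if it is topologically conjugate to all its $C^r$-small perturbations. The stability conjecture of Palis and Smale~\cite{PS} predicts that this property forces uniform hyperbolicity. For $r=1$ it was proved by Ma\~n\'e~\cite{Ma}, and by Hayashi~\cite{Hay2} for flows.

Every point of a symplectomorphism of a closed manifold is non-wandering, so the symplectic form of the conjecture says that a stable map is Anosov. Newhouse~\cite{N} settled the case $r=1$. He showed that a $C^1$-generic symplectomorphism is Anosov or has a dense set of quasi-elliptic periodic points. For Hamiltonian flows, with the $C^2$ topology on the Hamiltonian, the conjecture was proved by Bessa, Ferreira and Rocha~\cite{BFR} in dimension four, and by Bessa, Rocha and Torres~\cite{BRT} in every dimension.

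These proofs rest on Franks' lemma and on closing lemmas, which are tools of the $C^1$ topology. The perturbations met in mechanics are smooth. It is therefore natural to ask whether the conclusions, and in particular the abundance of elliptic orbits, survive in the smooth topology.

\subsection{Smooth star systems}

A \emph{star system} is one whose periodic orbits are robustly hyperbolic. In the $C^1$ topology this already implies uniform hyperbolicity, for diffeomorphisms~\cite{Aoki,Hay1}, for nonsingular flows~\cite{GW} and for Hamiltonians~\cite{BRT}.

Two kinds of examples are close to ours. Herman~\cite{He} found Hamiltonian flows on tori, with Diophantine symplectic forms, which have no closed orbits on a band of energy levels after any smooth small perturbation. They are star systems vacuously. Their stability comes from KAM theory and from the fact that Hamiltonian perturbations cannot change the direction of the rotation vector. They give no counterexample among symplectomorphisms, where the flux is free. On the other hand, there are non-Anosov maps which are conjugate to Anosov maps (see \cite{Ka,Le,Go}). These examples lie on the boundary of the Anosov maps, and their degeneracy is not robust.

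In this paper we construct an open set of maps of the second kind. To our knowledge these are the first non-Anosov symplectomorphisms which are structurally stable, or star, in the smooth topology.

The examples are close to skew products with two-dimensional fibers. Over a horseshoe, the fiber maps form a finite family of H\'enon-like \emph{letters}. A word in the letters is hyperbolic unless it spells a path in a certain graph. The circuits of this graph, after rescaling, reproduce the letters, and they do so while cancelling any small error in the letters. So the renormalization can be repeated forever for every nearby map, and this excludes uniform hyperbolicity. A Lyapunov function in the style of Lewowicz~\cite{Le} shows that all these maps are nevertheless expansive.

Three ideas are borrowed from other fields. Self-simulation with error correction is due to G\'acs~\cite{Ga}; see also~\cite{DRS}. The cancellation of systematic errors by composite words is familiar in quantum control~\cite{KV}. Lemma~\ref{dense} is a nilpotent version of the Solovay--Kitaev argument~\cite{DN}.

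\section{Basic definitions and statement of the results}

\subsection{Star property and stability}

Let $\mathrm{Symp}^r(M,\omega)$ be the space of $C^r$ symplectomorphisms of a closed symplectic manifold, with the $C^r$ topology. Following~\cite{BRT}, a \emph{Hamiltonian system} is a triple $(H,e,\mathcal E_{H,e})$, where $\mathcal E_{H,e}$ is a regular connected component of $H^{-1}(e)$. It has a continuation $\mathcal E_{\tilde H,\tilde e}$ for $(\tilde H,\tilde e)$ close to $(H,e)$. The system is \emph{Anosov} if $\mathcal E_{H,e}$ is a hyperbolic set of the flow.

\begin{definition}
A Hamiltonian system is a \textbf{$C^r$ star system} if all closed orbits in $\mathcal E_{\tilde H,\tilde e}$ are hyperbolic whenever $\tilde H$ is $C^r$-close to $H$ and $\tilde e$ is close to $e$. It is \textbf{$C^r$-structurally stable} if there are homeomorphisms $\mathcal E_{H,e}\to\mathcal E_{\tilde H,\tilde e}$ which preserve oriented orbits, depend continuously on such $(\tilde H,\tilde e)$, and reduce to the identity at $(H,e)$.
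\end{definition}

\subsection{Statement of the results}

\begin{maintheorem}\label{A}
There is an integer $r_0$ with the following property. For every $d\ge2$ there are a constant integral symplectic form $\omega$ on $\TT^{2d}$ and a $C^\infty$ symplectomorphism $f$ with a neighbourhood $\mathcal U$ in $\mathrm{Symp}^{r_0}(\TT^{2d},\omega)$ such that, for every $g\in\mathcal U$:
\begin{enumerate}
\item $g$ is topologically conjugate to the hyperbolic automorphism homotopic to $f$;
\item all periodic points of $g$ are hyperbolic;
\item $g$ is not Anosov.
\end{enumerate}
\end{maintheorem}

The next statement is an immediate consequence.

\begin{maincorollary}
For $r_0\le r\le\infty$ and in every even dimension at least four, there is a nonempty $C^r$-open set of structurally stable symplectomorphisms which are not Anosov and have no quasi-elliptic periodic point.
\end{maincorollary}

\begin{maintheorem}\label{B}
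For every $d\ge3$ there is a smooth Hamiltonian system on a closed $2d$-dimensional manifold, with integral symplectic form, which is a $C^r$ star system and is $C^r$-structurally stable for $r_0+1\le r\le\infty$. It is transitive, its closed orbits are dense, and no $C^r$-nearby system is Anosov.
\end{maintheorem}

The integer $r_0$ is large and we do not try to optimize it. Our method says nothing about surface maps, or about two degrees of freedom.

\section{A renormalization which corrects its own errors}

Fix a large even integer $D$ and put $W=1000D$. Two integers $K$ and $W'$, which depend only on $W$, are specified in \S\ref{circuits}. The other constants are chosen in the order
\[
n_0,\quad \eta,\quad L,\quad r_*,\quad \epsilon,\quad \lambda,\quad J,\quad P,\quad t,\quad N.
\]
The symbol $o(1)$ refers to $N\to\infty$.

\subsection{Letters and blocks}

For $z=(x,y)$ put $z^\pm=y\pm x$, and let $u=(1,1)$. We use the maps
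\begin{gather*}
\sH^s(z)=(x+sy,y),\qquad \sV_A(z)=(x,y+A'(x)),\\
\sT_\varphi(z)=(x+\varphi,y),\qquad \sY_c(z)=(x,y+c).
\end{gather*}
We call $s$ the \emph{compliance} of $\sH^s$. A \emph{tuning} is a polynomial $G$ of degree less than $D$ with $G(0)=0$. Put $\ell_G=-\sH\circ\sV_{x^D+G}\circ\sH$.

The \emph{model letter} with source $\zeta$, target $\zeta'$ and tuning $G$ is the map $z\mapsto\zeta'+\ell_G(z-\zeta)$. Its \emph{site coordinate} is $(z-\zeta)^+$. If source and target are both shifted by $cu$, the letter equals
\begin{equation}\label{model}
-\sH\circ\sV_A\circ\sT_\varphi\circ\sH\circ\sY_{-2c}.
\end{equation}
Here $\varphi$ and $A$ do not depend on $c$, and $A$ is a translate of $x^D+G$ plus a linear function. If we compose maps $\ell_{G_i}$ and add a vector $X_i$ before the $i$-th one, the site coordinates satisfy
\begin{equation}\label{rec}
x_{i+1}+2x_i+x_{i-1}+2\bigl(Dx_i^{D-1}+G_i'(x_i)\bigr)=X_{i+1}^+-X_i^-.
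\end{equation}

Let $\cF$ be the space of divergence-free vector fields $E(z,\nu)$ which are polynomials of degree at most $W$ in $z$ and at most $W'$ in a parameter $\nu$. Let $\cF'$ be the hyperplane on which $E(0,0)$ is horizontal.

A \emph{closed word} consists of points $0=\zeta_0,\zeta_1,\dots,\zeta_n=0$, tunings $G_i$ and \emph{features} $\nu_i\in(0,1)$, for $0\le i<n$. Its \emph{value} is $\ell_{G_{n-1}}\circ\dots\circ\ell_{G_0}$. Its \emph{response} to $E$ is the first variation of the value when $X_i=E(\zeta_i,\nu_i)$ is added before the $i$-th letter. We write the response as a vector field acting at the start of the word.

\begin{lemma}\label{access}
There is an odd $n_0$ such that, for every $\eta>0$, some closed word $w$ of length $n_0$, whose tunings have coefficients smaller than $\eta$, has these properties.
\begin{enumerate}
\item Its value is $-\Phi$, where $\Phi=\sH^{2n_0}+O(|z|^{D-1})$.
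\item Consider the $W$-jets at $0$ of the value and of the responses to a basis of $\cF'$, constant terms included. As a function of the linear coefficients of the tunings, they define a submersion onto the space of area-preserving and divergence-free jets.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $E\in\cF'$ as a variable of square zero. The site coordinates $x_i$ of a closed word are then power series in the initial point $z$ and in $E$. Give weight one to $x$, $y$ and $E$. We take Hamiltonians modulo terms independent of $z$ and terms of sufficiently high weight. Varying the coefficient of $x^k$ in $G_i$ amounts to preceding the word by the Hamiltonian flow of $x_i^k$.

Consider all closed words whose tunings are combinations of $x^2$ and $x^3$. Let $\mathfrak m$ be the span of all their $x_i$, and let $\mathfrak h$ be the span of all their $x_i^2$ and $x_i^3$. Both spaces are invariant under composition with such words. Differentiating, we see that both are invariant under Poisson bracket with $\mathfrak h$.

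We claim that $\mathfrak h$ contains all series of weight at least two. For zero tunings, the part of weight one of $x_i$ is
\[
(-1)^i\bigl(x+(2i+1)y+d_i(E)\bigr),
\]
with $d_i$ linear. Hence the parts of weight two of elements of $\mathfrak h$ form a Lie algebra which projects onto the quadratic forms. The kernel is an $\mathfrak{sl}_2$-submodule of $(\cF')^*\otimes\langle x,y\rangle$. If it is proper, some $E\neq0$ annihilates it. In that case
\[
\sum c_i\bigl(x+(2i+1)y\bigr)^2=0\quad\Longrightarrow\quad\sum c_i\,d_i(E)\bigl(x+(2i+1)y\bigr)=0.
\]
So $d_i(E)$ and $i\,d_i(E)$ are polynomials of degree at most two in $i$, and $d_i(E)$ is affine in $i$. By \eqref{rec}, $E(\zeta',\nu')^+=E(\zeta,\nu)^-$ for all arguments. Thus $E$ is a constant vertical field, which is impossible in $\cF'\setminus\{0\}$.

So the leading parts of elements of $\mathfrak h$ include all of weight two. Brackets with an element $x_i^3$ then give all of weight three, and these two weights generate the higher ones. This proves the claim. Since $x+y\in\mathfrak m$, taking brackets shows that $\mathfrak m$ contains all series.

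Let $\mathfrak m(v)$ be the span of the site coordinates of a word $v$, and choose $v$ so that its dimension is maximal. Appending any word to $v$ does not enlarge this span. Hence $\mathfrak m\circ v\subset\mathfrak m(v)$, and $\mathfrak m(v)=\mathfrak m$. This is (2) for $v$. Maximal rank holds on a Zariski open set of tunings, so it holds for arbitrarily small ones.

Finally, append a closed word of length at least $D$ which makes the total length odd. Property (2) persists. For $k<D$ the powers $(x+(2i+1)y)^k$ of its sites span the forms of degree $k$. So the implicit function theorem provides small tunings for it which give (1).
\end{proof}

\begin{lemma}\label{block}
For large $L$ there are closed words whose values have the $W$-jets of $I=\Phi^{2L}$ and of $-\Phi^{2L+1}$, whose responses to $\cF'$ have zero $W$-jet, and which satisfy Lemma~\ref{access}(2).
\end{lemma}

\begin{proof}
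Let $\bar w$ be $w$ with each $G(x)$ replaced by $G(-x)$. Concatenate $2L$ words $w,\bar w,w,\dots$, which we call \emph{syllables}. Since $\ell_{G(-x)}(z)=-\ell_G(-z)$, the value is $\Phi^{2L}$. If $\psi$ is the response of $w$, the total response is $\sum_{s<2L}(-1)^s(\Phi^*)^s\psi$.

The operator $\Phi^*$ is unipotent on jets. Write $\psi=\psi_0+\Phi^*\psi_0$ and $\pi(s)=(\Phi^*)^s\psi_0$. Then $\pi$ is a polynomial of bounded degree, and the total response is $\pi(0)-\pi(2L)$. There are numbers $c_s=O(1/L)$ such that $\sum c_s\pi(s)=\pi(2L)-\pi(0)$ for all polynomials of this degree. By Lemma~\ref{access}(2) we can change $\psi$ in the $s$-th syllable to $\psi+(-1)^sc_s\psi_0$ without changing the jet of its value. (That lemma holds for jets of any order, and here we use order $W+1$.) The total response then vanishes. The case of $2L+1$ syllables is the same.
\end{proof}

Given two orbits, write $\Delta=(\Delta x,\Delta y)$ for their difference and put $Q=\Delta x\,\Delta y$. Primes denote values after a map.

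\begin{lemma}\label{convex}
Let $\eta$ be small.
\begin{enumerate}
\item Across a model letter, $Q'-Q=\Delta y^2+\Delta y'^2+\alpha\,(\Delta x+\Delta y)^2$ with $\alpha\ge-C\eta$. If one of the two site coordinates has modulus at least $1$, then $Q'-Q\ge c(|\Delta|^2+|\Delta'|^2)$.
\item Let $\rho$ be the larger norm of the two initial points. Across a syllable, $Q'-Q\ge c\bigl(\Delta y^2+\min(\rho,1)^{D-2}\Delta x^2\bigr)$.
\item Let $\sH^n$ be the linear part of $I$. Across $I$, for small $\rho$,
\[
Q'-Q\ge \tfrac{2}{3n}(\Delta x'-\Delta x)^2+c\rho^{D-2}\Delta x^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\alpha$ is the divided difference of $Dx^{D-1}+G'$ between the two site coordinates.

Near $0$, the map $\Phi$ has a generating function $(x'-x)^2/4n_0+S_D+O(|z|^{D+1})$. For small $\eta$ the form $S_D$ is close to $\sum_i(x+(2i+1)y)^D$, so its second derivative in the direction $x'-x=0$ is at least $c|z|^{D-2}$. Now $Q'-Q$ is the mean of the Hessian over the segment joining the two orbits, evaluated on $(\Delta x,\Delta x')$. This gives (2) for $\rho$ below a constant independent of $\eta$. The same argument gives (3).

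For larger $\rho$, some site coordinate is bounded away from $0$. Its coefficient $\alpha$, together with the terms $\Delta y^2$, controls all the site differences in the syllable. For small $\eta$ this absorbs the terms $-C\eta$.
\end{proof}

Estimate (3) depends only on the terms of degree less than $D$ and on a $C^{W+1}$ bound. We fix a radius $r_*$ on which it holds for all the maps close to $I$ considered below. We then fix $\epsilon$, small in terms of $L$ and $r_*$.

\subsection{A graph which describes itself}\label{graph}

Let $N$ be a large multiple of an integer $J$. The vertices of our graph are pairs (line, $p$), where $p\in\{0,\dots,N\}$ is the \emph{position}. The lines are called $s,r_1,\dots,r_m,d,\pi$. There are $m$ sets of positions $\Pi_1,\dots,\Pi_m$, called \emph{tables}.

An edge \emph{type} $\theta$ has a source line, a target line, a step and a table. For each $p$ in its table there is an edge $(\theta,p)$ from position $p$ to position $p+\text{step}$. The types are as follows, where $1\le i\le m$.
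\begin{center}
\begin{tabular}{llll}
type & lines & step & table\\ \hline
hub & $\pi\to s$ & $0$ & $\{N\}$\\
spine & $s\to s$ & $-1$ & $\{1,\dots,N\}$\\
exit $i$ & $s\to r_i$ & $0$ & $\Pi_i$\\
return $i$ & $r_i\to r_i$ & $-1$ & $\{1,\dots,N\}$\\
link $i$ & $r_i\to d$ & $i$ & $\{0\}$\\
dispatch & $d\to d$ & $J+m$ & its own\\
entry & $d\to\pi$ & $J$ & its own\\
left, right & $\pi\to\pi$ & $J-1$, $J+1$ & one each\\
program types & $\pi\to\pi$ & $J$ & one each
\end{tabular}
\end{center}
The program types are idle, flip, up, down, $\mathrm{up}_T$, $\mathrm{up}_0,\dots,\mathrm{up}_{30}$, corrector, two valley types and two cubic types. The $\Pi_i$ are the tables which appear in the rows other than ``exit''. So $m$ and the number of types are fixed.

Each type has an \emph{ideal block} $B_\theta=g_\theta\circ I$. The \emph{gate} $g_\theta$ is close to the identity, and equals it unless otherwise stated. The one exception is flip, whose ideal block is $-\Phi^{2L+1}$.

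For each type take a copy of the corresponding word of Lemma~\ref{block}, and modify these words slightly as follows.
\begin{itemize}
\item Replace the features by fractions $\nu/J$. From now on the integer $\nu$ is called the feature. We require all features of all types to be more than $K+1$ apart from each other and from $0$. We also require $\nu\equiv i \pmod m$ when the type has table $\Pi_i$.
\item Choose a small $P>0$ and a point near $0$ for each line. Let the word of $\theta$ start at the point of its source line, and end at the point of its target line plus $(\text{step})Pu$.
\item Move the points so that $P$ and the coordinates $\zeta^\pm$ of all line points and interior points are rationally independent.
\end{itemize}
Then multiply $P$ and all the points by a large number $t$.

For each edge $(\theta,p)$, let $(\theta,p,j)$ be the $j$-th model letter of the word of $\theta$, with source and target shifted by $pPu$. The \emph{block} of the edge is the composition of these letters, read in coordinates centred at its source and target. From now on, the response of a block to $E\in\cF$ refers to inserting the field $E((z-pPu)/t,\nu/J)$ before each letter. As $t\to\infty$ this tends to the response defined earlier.

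By the implicit function theorem we can correct the linear coefficients of the tunings by less than $\epsilon$, so that each block has the $W$-jet of $B_\theta$ and zero response to $\cF'$. We call the result the \emph{model library}.

Two consecutive letters form a \emph{legal} pair if they follow each other inside a block, or across two consecutive edges of the graph.

\begin{lemma}\label{legal}
Let $t$ be large. Suppose that an orbit of maps $C^0$-close to the letters has site coordinates of modulus less than $1$ at three consecutive letters. Then the last two form a legal pair.
\end{lemma}

\begin{proof}
Apply \eqref{rec} with $X_i$ equal to the target of letter $i-1$ minus the source of letter $i$. The left side is bounded. By rational independence, the right side vanishes only if the pair $(i,i+1)$ is legal. Before the multiplication by $t$ it takes finitely many values modulo $2P\mathbb Z$. So its nonzero values have modulus at least $ct$.
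\end{proof}

A \emph{circuit} is a path which starts with the hub edge and ends at its first return to $(\pi,N)$. It runs down the spine to some $p\in\Pi_i$, takes exit $i$, returns to position $0$ and takes link $i$. We call this much its \emph{address part}.

After $k$ dispatch edges the position is $\nu+kJ$, with $\nu=i+mk$. We choose the dispatch and entry tables so that an entry is possible exactly when $\nu$ is a feature. Write positions on the line $\pi$ as (lane) $+$ (time)$\cdot J$, with lane in $[0,J)$. The circuit enters $\pi$ in lane $\nu$. From there it follows a unique path to $(\pi,N)$, the \emph{program} of $\nu$, which we specify in \S\ref{circuits}.

A feature $\nu\equiv i$ names a pair $(\theta,j)$ such that $\theta$ has table $\Pi_i$. Therefore \emph{circuits correspond bijectively to letters} $(\theta,p,j)$. The address part depends only on $(\theta,p)$, and the rest depends only on $\nu$.

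\subsection{Two lemmas on nilpotent groups}

Edges cannot be traversed backwards. The first lemma makes up for this, by means of identities of Mal'cev type (compare~\cite{NT}).

\begin{lemma}\label{ore}
Let $\Gamma$ be nilpotent of class at most $K$, with generators $a_0,\dots,a_k$, and let $R\ge k+2$. There are $Z\in\Gamma$ and $n\le R^{C(K)}$ with this property: for every word $\gamma$ of length at most $R$ and exponent sum zero, $\gamma Z$ is a product of exactly $n$ generators.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is free nilpotent. Let $\Gamma_j$ be its lower central series. Call $z\in\Gamma_j$ \emph{available} if there are positive words $v,v'$ of equal bounded length with $v'\equiv vz$ modulo $\Gamma_{j+1}$. The elements $a_0^{-1}a_i$ are available. If $z$ is available and $a$ is a generator, then $v'avvv'$ and $vav'v'v$ differ by $[z,a]^{\pm1}$ modulo $\Gamma_{j+2}$. Hence, for $j\ge2$, $\Gamma_j/\Gamma_{j+1}$ is generated by at most $R^{C}$ available elements.

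Suppose that all the $\gamma Z$ are represented modulo $\Gamma_j$ by positive words of one common length, at most $R^C$. By commutator collection, the discrepancies are products of at most $R^{C'}$ available elements and their inverses, modulo $\Gamma_{j+1}$. For each such element, append $R^{C'}$ copies of $v$ and of $v'$ to $Z$ and to all the words. Exchanging copies of $v$ and $v'$ now removes the discrepancy modulo $\Gamma_{j+1}$. After $K$ steps we are done.
\end{proof}

\begin{lemma}\label{dense}
Let $\alpha$ be an automorphism of a simply connected nilpotent Lie group $\cN$, with all eigenvalues within $\varepsilon<1/2$ of $1$. Suppose that the logarithms of the elements $\alpha^l(g_i)$, $l\ge0$, generate the Lie algebra. Let $\cN_*$ be the subgroup generated by the generalized eigenspaces of the eigenvalues different from $1$. Then, for every $k$, each element of a given compact subset of $\cN_*$ lies within $C(2\varepsilon)^k$ of a word of length at most $C3^k$ in the $\alpha^l(g_i)$ with $l\le k+C$.
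\end{lemma}

\begin{proof}
Put $\partial g=\alpha(g)g^{-1}$. The subgroup $\cN_*$ is normal and $\alpha$ is unipotent on the quotient. So some iterate of $\partial$ maps $\cN$ into $\cN_*$. On the abelianization of $\cN_*$, $\partial$ acts as the invertible map $\alpha-1$. The words form a Zariski dense subgroup. Hence finitely many words $b_i\in\cN_*$ give a basis of this abelianization.

Given a vector, subtract the nearest point of the lattice spanned by the $b_i$, apply $(\alpha-1)^{-1}$ to the remainder, and repeat $k$ times. This expresses the vector, up to $O((3\varepsilon/2)^k)$, as an integer combination of the $\partial^lb_i$ with $l\le k$. The coefficients with $l\ge1$ are bounded. The element $\partial^lb_i$ is bounded and has length $O(2^l)$.

The resulting word differs from the target by an element of $[\cN_*,\cN_*]$ of size polynomial in $k$, up to the stated error. Correct it one term of the lower central series at a time. A real multiple of $[b_{i_1},\dots,b_{i_j}]$ is obtained by approximating the same multiple of $b_{i_1}$ and then taking commutators. Each step costs a factor polynomial in $k$.
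\end{proof}

\subsection{Circuits reproduce the letters}\label{circuits}

Put
\[
\sigma=N^{-D^4},\qquad\tau=N\sigma,\qquad\varrho=N^D\tau,\qquad R=N^{2D},\qquad\delta=M\sigma^{D-2},
\]
where $M\in[1,N^{1/10}]$ is specified below. We write $X\lesssim Y$ if $|X|\le C\sigma^{-c}Y$ with an absolute exponent $c$. We take $D$ so large that $\sigma^{-c}\le\delta^{-1/100}$ in every instance. A quantity is \emph{negligible} if it is $O(\delta^{25})$.

\smallskip
\noindent\emph{The programs.}
Let $\lambda>1$ be close to $1$ and let $\Lambda=\mathrm{diag}(\lambda,\lambda^{-1})$. The gates of up and down are $\Lambda$ and $\Lambda^{-1}$. The linear part of $\Lambda\circ I$ is diagonal in coordinates $(\tilde x,y)$, where $\tilde x=x+\text{const}\cdot y$. The gate of $\mathrm{up}_T$ is $\sT_\tau\circ\Lambda$. The gate of $\mathrm{up}_k$ is $\Lambda$ followed by the flow of the Hamiltonian $\tilde x^{D-k}y^k$ for a fixed small time.

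An \emph{excursion} consists of $l_*$ up edges followed by $l_*$ down edges, with $l_*$ of order $\log N$. Let $\Theta$ be an excursion followed by a left edge. A \emph{slot} consists of $K+1$ copies of $\Theta$ followed by $K+1$ right edges. In a slot, at most one up edge may be replaced by $\mathrm{up}_T$ or by some $\mathrm{up}_k$.

Each edge has an \emph{amplitude} $a$, which is multiplied by $\lambda^{\pm1}$ at each dilation. Let $b$ and $a_0$ be the powers of $\lambda$ nearest to $\sigma^{D/5}$ and to $(N^{1/10}\delta)^{1/2}$. The address part has amplitude $b$. The program of $\nu$ idles until time $J$ and then has three parts.
\begin{enumerate}
\item Go down to amplitude $a_0$, take a cubic edge and a stretch of valley edges, and go up to amplitude $1$.
\item The \emph{summit}: take $J-\nu$ copies of (excursion, idle), the corrector edge, a string of slots, and $\nu$ copies of $\Theta$.
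\item Go down to amplitude $a_0$, take the second cubic edge and the second valley stretch, go up to amplitude $b$, flip, and idle until position $N$.
\end{enumerate}
The length of each part is independent of $\nu$. The slots stay in the lanes $\nu-K-1,\dots,\nu$. The final copies of $\Theta$ lead to lane $0$, merging on the way with the programs of the smaller features. So the programs are compatible, and they define the remaining tables. Part (3) is common to all of them.

\smallskip
\noindent\emph{The slots.}
We must allow for errors here. Suppose that the block of each edge is $B_\theta$ preceded by an infinitesimal vector field, which is a polynomial in $p$ of degree at most $6W$. To a type we attach three data: its step, the $(W+1)$-jet of $B_\theta$ in the variables $(x,y,\tau)$, and the $W$-jet of this field. Such triples form a group, in which the step acts by translating $p$.

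The triples with upper triangular unipotent linear part form a nilpotent subgroup. Let $K$ exceed its dimension and its class. Powers of its elements are polynomial in the exponent. We take $W'$ large enough, in terms of $W$, to bound the degrees in $\nu$ which arise in this way below.

Let $U$ be the triple of the type up. Conjugation by $U$ has eigenvalues $\lambda^j$ with $|j|\le W+2$. Let $\hat g_k$ be the component of $\log(\mathrm{up}_k\circ U^{-1})$ in the generalized eigenspace with the eigenvalue of $\tilde x^{D-k}y^k$. Define $\hat T$ in the same way from $\mathrm{up}_T$, using the eigenvalue of the horizontal translation. Consider the elements
\begin{equation}\label{gamma}
\gamma=\exp\Bigl(\sum_{k\le30,\ i\le D}c_{k,i}(\operatorname{ad}\hat T)^i\hat g_k\Bigr)\circ\exp(c\,\hat T),\qquad|c|,|c_{k,i}|\le1 .
\end{equation}

\begin{lemma}\label{slots}
Let $\lambda$ be close enough to $1$. There is a string of slots $Z$ with at most $N^{1/100}$ edges, and with $\lambda^{Dl_*}\le N^{1/100}$, which has the following property. For all coefficients in \eqref{gamma} and every $\nu$, some string $Z'$ of the same length satisfies
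\[
\Theta^\nu\circ Z'=\gamma\circ\Theta^\nu\circ Z+O(\sigma^{W}).
\]
The strings do not depend on the errors.
\end{lemma}

\begin{proof}
Take the free nilpotent Lie algebra of class $K$ on $32$ copies of $\mathbb R[s]/\prod_j(s-\lambda^j)^K$, with $\alpha$ acting by multiplication by $s$. Whatever the errors are, it maps to our Lie algebra. The generators go to $\log(\mathrm{up}_k\circ U^{-1})$ and $\log(\mathrm{up}_T\circ U^{-1})$, and $\alpha$ goes to conjugation by $U^{-1}$. The element \eqref{gamma} comes from $\cN_*$. By Lemma~\ref{dense} it is approximated, to any prescribed power of $N$, by a word in the conjugates of these $32$ elements by $U^{-l}$, $1\le l\le l_*$. Both the length of this word and $\lambda^{l_*}$ are bounded by powers of $N$ whose exponents tend to zero as $\lambda\to1$.

The elements $\Theta^{-k}\gamma\Theta^k$ with $0\le k\le K$ generate the same group as $\gamma$, $[\gamma,\Theta]$, $[\gamma,\Theta,\Theta],\dots$. So $\gamma'=\Theta^{-\nu}\gamma\Theta^\nu$ is a word of bounded length in them. The conjugates of the $32$ elements by $\Theta^{-k}U^{-l}$ are exactly the quotients $\Sigma_0^{-1}\Sigma$, where $\Sigma$ is a slot and $\Sigma_0$ is the slot with no replacement. Now apply Lemma~\ref{ore} to $\gamma'$, with the slots as generators.
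\end{proof}

In the rest of this subsection there are no errors. Let $\Xi$ be the Poincar\'e--Dulac change of coordinates which turns the semisimple part of $U$ into $\Lambda$. It equals $(\tilde x,y)+O(|z|^{D-1})$. In these coordinates $\hat g_k$ is a constant multiple of $x^{D-k}y^k$, and $\hat T$ is $\tau\partial_x$, up to terms divisible by $(xy)^{D/2-1}$. These terms are negligible on the scales used below. So are the remainders of the jets, by Cauchy's estimates on $|x|,|y|,|\tau|\le1/N$.

The gate of the corrector is a horizontal translation composed with the flow of a polynomial. We choose it to cancel the net translation of $Z$, and all the terms containing $\tau$ in the part of degree $D$ in $(x,y,\tau)$ of the Hamiltonian of $Z$. Its coefficients of degree $k<D$ in $(x,y)$ are $O(\varrho^{D-k})$.

\smallskip
\noindent\emph{Rescaling.}
At an edge of amplitude $a$ we use the coordinates
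\[
X=\frac{x}{\sigma a},\qquad Y=\frac{ay}{\sigma\delta}.
\]
They absorb the dilations. A Hamiltonian $x^ky^l$ becomes
\begin{equation}\label{scale}
\sigma^{k+l-2}\,a^{k-l}\,\delta^{l-1}X^kY^l .
\end{equation}
In particular $I$ has compliance $n\delta/a^2$.

The \emph{core} of a circuit consists of its edges of amplitude greater than $b$. Let $M$ be the sum over the core, with $Z$ as the string of slots, of $a^D$ times the coefficient of $x^D$. Then $M\le N^{1/10}$ and $M\to\infty$. Outside the core the nonlinear terms of $I$ are negligible for orbits which start in $|z|\le R$. Indeed, the unscaled coordinates are $\lesssim\delta^{1/5}$ there.

Move the linear shears of the core to its two ends, taking the place where $\gamma$ acts as reference, and call the remaining map $\mathcal C$. It is composed of horizontal translations and of flows of the terms \eqref{scale}, in which
\begin{equation}\label{rigid}
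X\text{ is replaced by }X+sY,\qquad|s|\le N^{1/10}\delta/a^2 .
\end{equation}
The terms of degree $D$ containing $\tau$ have been cancelled, except for those of $\gamma$. The terms of higher degree are $O(\sigma^{2/3})$. Therefore
\begin{equation}\label{core}
\mathcal C=\sV_{A(\cdot,\,q)}\circ\sT_\varphi+O(\sigma^{2/3}),\qquad q=N\delta Y ,
\end{equation}
where $A(\cdot,0)$ is monic of degree $D$.

Since $\tau=N\sigma$, the coefficients in \eqref{gamma} suffice to prescribe any bounded $\varphi$ and any bounded lower coefficients of $A(\cdot,0)$. They also allow us to add $X\sum_{k\le30}b_kq^k$ with any bounded $b_k$. Apart from this sum, the first $31$ derivatives of $\mathcal C$ in $q$ tend to zero. This follows from \eqref{rigid}, because each derivative costs at most $N^{-9/10}a^{-2}$, while the terms carry a factor $a^D$.

\smallskip
\noindent\emph{The link between two cores.}
In the scaled coordinates, let the return edges have gate $\sY_{-2P}$. The address part is then a fixed shear followed by the translation $(c_1p+c_2p^2,-2Pp)$, where $c_1,c_2\lesssim\delta^{3/5}$.

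The valley gates are shears $\sH^s$ with small $s\ge0$. By choosing $s$ and the number of valley edges, we give any values $L_+,L_-$ near $1$ to the total compliances from a core to the hub and from the hub to the next core. The cubic gates add $-\mu Y^2/2$ to $X$ after a core and $\mu Y^2/2$ before a core. Write $Y=-Pp+\upsilon$ at the exit of a core. At the entrance of the next core we have $Y'=-Pp-\upsilon$ and
\[
X'=-X-(L_++L_-)\upsilon+\mu\upsilon^2+\bigl((L_+-L_-)P+c_1\bigr)p+(\mu P^2+c_2)p^2 .
\]
Choose $L_++L_-=2$, and make the last two terms vanish. Then $\mu\lesssim\delta^{3/5}$. By \eqref{scale} the unscaled cubic gates have size $\lesssim\delta^{1/10}$.

Define the \emph{hub chart} by adjusting the scaled coordinates at the hub with a fixed horizontal shear, so that the passage from a core to the hub becomes exactly $-\sH$. In this chart, up to negligible terms, the circuit of $e=(\theta,p,j)$ is
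\begin{equation}\label{letter}
F_e=-\sH\circ\mathcal C\circ\sH\circ\bigl(X+\mu(Y+Pp)^2,\,Y\bigr)\circ\sY_{-2Pp}.
\end{equation}

\begin{proposition}\label{exact}
The programs can be chosen so that the following holds.
\begin{enumerate}
\item On $|z|\le R$, each $F_e$ is $\sigma^{1/2}$-close in $C^{W+1}$ to a model letter with the source and target of $e$. Its tuning is $o(1)$-close to that of the model library.
\item For all real $p\in[0,N]$, the block formed from the $F_e$ has the $W$-jet of $B_\theta$ and zero response to $\cF'$, up to terms which are negligible together with their derivatives in $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\varphi$ and $A(\cdot,0)$ as in \eqref{model}, and leave the numbers $b_0,\dots,b_{30}$ of each pair $(\theta,j)$ free. Then \eqref{core} gives (1), provided $b_0=o(1)$.

In the coordinate $z-pPu$, the map \eqref{letter} depends on $p$ only through the argument $Y$ of $\mathcal C$. Put $q=-N\delta Pp$. We impose the equations in (2) on the Taylor coefficients in $q$ of order at most $30$. As $N\to\infty$ this finite system converges, in $C^1$, to the same system for the model library with $x\sum b_kq^k$ added to each tuning. The limit system has the solution $b_k=0$. Its differential there is onto, by the submersion property of Lemma~\ref{block}, applied to each power of $q$. So the actual system has a solution $b_k=o(1)$. The Taylor remainder is negligible since $q\lesssim\delta$. Lemma~\ref{slots} realizes the solution by strings of slots.
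\end{proof}

\subsection{Contraction of the errors}

A \emph{block error} is a family $\beta_{\theta,p}$ of $W$-jets of divergence-free vector fields. It is a \emph{shift} if
\[
\beta_{\theta,p}=\varepsilon(\theta,p)\,(u-B_\theta^*u),
\]
that is, if each block is infinitesimally conjugated by a translation along $u$. Such a field is a constant plus $O(|z|^{D-2})$. We use five classes:
\begin{itemize}
\item[$\cB_1$:] all block errors;
\item[$\cB_2$:] all shifts;
\item[$\cB_3$:] errors which, for each type, are polynomial in $p$ of degree at most $3W$;
\item[$\cB_4$:] shifts in which $\varepsilon$ is polynomial in $p$ of degree at most $6W$;
\item[$\cB_5$:] elements of $\cB_4$ in which $\varepsilon$ does not depend on $\theta$.
\end{itemize}
The norms are the suprema of $|\beta|$ or $|\varepsilon|$. For polynomials they are taken over $[0,N]$.

\begin{definition}
A family of area-preserving maps of $\{|z|\le R\}$, indexed by the letters, is an \textbf{admissible library} if it satisfies two conditions. First, Proposition~\ref{exact}(1) holds with $2\sigma^{1/2}$ in place of $\sigma^{1/2}$. Second, up to negligible terms, the $W$-jets of its blocks are those of $B_\theta\circ(\mathrm{id}+\beta_{\theta,p})$, where
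\[
\beta=\beta_1+\dots+\beta_5,\qquad\beta_k\in\cB_k,\qquad\|\beta_k\|\le\delta^{s_k},
\]
and $(s_1,\dots,s_5)=(20,\ 19.1,\ 18,\ 17.15,\ 17.1)$.
\end{definition}

The model library is admissible.

\begin{proposition}\label{renorm}
The circuits of an admissible library form an admissible library, when read in a suitable chart with constant Jacobian which is $\delta^{10}$-close to the hub chart. The conclusion persists, with the same chart, if at each use the letters are changed by $O(\delta^{40})$ in $C^W$ while keeping their $C^{W+1}$ bounds.
\end{proposition}

\begin{proof}
Along a circuit which starts in $|z|\le R$, the unscaled coordinates and their derivatives are $O(\sigma^{1/2})$. So the Taylor remainders of the blocks contribute $O(\delta^{100})$ in $C^{W+1}$. By \eqref{scale}, an error of size one at amplitude $a$ becomes a field with vertical part $\lesssim a/\delta$ and horizontal part $\lesssim1/a$. This gives the first condition of admissibility. It also shows that terms quadratic in $\beta$, and negligible terms, contribute $O(\delta^{22})$ to the new blocks. We put them in the new $\beta_1$.

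It remains to study the linear map from old block errors to new ones. We carry the error of each edge to the start or the end of its circuit, according to its side of $\gamma$. The resulting field is analytic on $|z|\le\sigma^{-1/4}$, so we may replace it by its Taylor polynomial of degree $W$.

\smallskip
\emph{Step 1: an error common to a block produces only a shift.} Suppose that every letter of the new block $(\theta,p)$ is preceded by the same $E\in\cF$. In the coordinate $z-pPu$, write $E=E'+\varepsilon E_*$ with $E'\in\cF'$ and
\[
E_*=(-2\mu Y,2)=u+(-1-2\mu Y,1).
\]
Thus $2\varepsilon$ is the vertical component of $E(0,0)$. The response to $E'$ is negligible. By \eqref{letter}, the second summand of $E_*$ is the unit vertical field at the entrance of $\mathcal C$. Commuting this field past all the cores amounts to differentiating the block in $p$, which is negligible. After the core it becomes $-u$, and cancels the $u$ of the next letter. So the response is the shift $\varepsilon(u-B_\theta^*u)$.

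\smallskip
\emph{Step 2: the classes $\cB_1$ and $\cB_2$.} The errors in the address part are common to a block and are $\lesssim\delta^{-4/5}\|\beta\|$. By Step 1 they give an element of $\cB_2$. If $\beta$ is a shift, they are constant horizontal fields, because the blocks there have linear part $\sH^n$. They then lie in $\cF'$ and have no effect.

The rest of the circuit does not depend on $p$. Its errors depend on $p$ only through the change to the coordinate $z-pPu$. So they give an element of $\cB_3$, of size $\lesssim\delta^{-1}\|\beta\|$.

\smallskip
\emph{Step 3: polynomial errors are almost common to a block.} Let $\beta$ lie in $\cB_3$, $\cB_4$ or $\cB_5$, with norm one. Then Lemma~\ref{slots} applies. In the rewritten circuit, everything before $\gamma$ depends polynomially on $\nu$ and on $p$. Indeed, $\nu$ enters only through the lane, the number of dispatch edges, and powers of unipotent elements. Everything after $\gamma$ is the same for all letters. Also $\gamma$ acts at the same position for all letters.

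Use the Poincar\'e--Dulac coordinates of the perturbed $U$. They differ from $\Xi$ by a fixed infinitesimal field, which we count as an error on each side of $\gamma$. In these coordinates $\hat T$ and $\hat g_k$ contain only monomials with the right eigenvalue under $\Lambda$. Thus the Hamiltonians of $\hat T$ and $\hat g_0$ are multiplied by $1+\varepsilon_T$ and $1+\varepsilon_0$, where $\varepsilon_T,\varepsilon_0\lesssim1$, up to terms with an extra factor $xy\lesssim\delta$.

The $\hat g_k$ with $k\ge1$ are used only to produce $xy^k$. Their errors are therefore multiples of $y^{k-1}$ (a constant if $k=1$), of $xy^k$, or of higher monomials with the same eigenvalue. In the scaled coordinates all of these are $\lesssim\delta$.

Hence, up to an error $\lesssim\delta$, the element $\gamma$ is conjugated by a diagonal linear map which is the same for all letters. As in Step 2, the error $\lesssim\delta$ contributes to $\cB_3$.

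We now change the hub chart twice. A rescaling of $Y$ makes the diagonal map area-preserving. It adds errors $\lesssim1$ on both sides of $\gamma$, of the same two kinds as before. Then a conjugation by the error after $\gamma$, cut off outside $|z|\le N^2$, moves that error to the start of every letter. After this, the letters of each block $(\theta,p)$ are preceded by a common $E\in\cF$. By Step 1 we get a shift, and its $\varepsilon$ is polynomial in $p$. A translation of the chart along $u$ subtracts any constant from $\varepsilon$.

\smallskip
\emph{Step 4: the size of this shift.} Let $\beta\in\cB_3$. Errors outside the core are $\lesssim\delta^{-4/5}$. Errors in the core do not depend on $\theta$. They depend on $p$ only through $Y$, and by \eqref{scale} and \eqref{rigid} their variation is $\lesssim1/a\lesssim\delta^{-1/5}$. After subtracting a constant we get an element of $\cB_4$ of size $\lesssim\delta^{-4/5}$.

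Let $\beta\in\cB_4$. The errors in the address part and on the dispatch and entry edges are horizontal and independent of $z$, so they have no effect. The other errors do not depend on $\theta$. So the shift lies in $\cB_5$. Outside the core the errors are constant fields, and horizontal shears do not change their vertical components. By \eqref{rigid}, for any partial composition in the core we have
\[
\partial_Y\partial_XY'\lesssim\delta,\qquad\partial_Y^2Y'\lesssim\delta^2 .
\]
Hence the constant fields in the core contribute $\lesssim\delta^{1/2}$ to the variation of $\varepsilon$. The terms $O(|z|^{D-2})$ contribute $\lesssim\delta$. The diagonal map contributes $\lesssim1$.

Let $\beta\in\cB_5$. Then $\mathrm{up}_T\circ U^{-1}$ and $\mathrm{up}_0\circ U^{-1}$ are merely conjugated by a translation. The field which changes $\Xi$ is a constant plus $O(|z|^{D-2})$. Neither has a linear term, so $\varepsilon_T=\varepsilon_0=0$. The shift is therefore $\lesssim\delta^{1/2}$.

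\smallskip
\emph{Step 5: conclusion.} Up to factors $\delta^{-1/100}$, the gains which are not negligible are
\[
\begin{array}{c|ccccc}
\text{from}&\cB_1&\cB_2&\cB_3&\cB_4&\cB_5\\ \hline
\text{to }\cB_2&\delta^{-4/5}&&&&\\
\text{to }\cB_3&\delta^{-1}&\delta^{-1}&\delta&\delta&\delta\\
\text{to }\cB_4&&&\delta^{-4/5}&&\\
\text{to }\cB_5&&&&1&\delta^{1/2}
\end{array}
\]
With our exponents $s_k$, every contribution to $\cB_k$ is $o(\delta^{s_k})$.
\end{proof}

\section{Stable symplectomorphisms need not be Anosov - proof of Theorem~\ref{A}}

\subsection{The open set}

Fix $N$, and let the fiber be $\mathbb R^2/(M_0\mathbb Z)^2$ for a huge integer $M_0$. We extend each letter \eqref{model} of the model library to the fiber as
\[
-\sH\circ\sV_A\circ\bigl(x+y+\chi(y),\,y\bigr)\circ\sV_S .
\]
On $[-10R,10R]$ we keep $A$, and we set $\chi=\varphi$ and $S'=-2Pp$. The functions $A-x^2/2$, $S-x^2/2$ and $\chi$ are $M_0$-periodic. The function $\chi$ has mean zero, with $|\chi|\le|\varphi|$ and $|\chi'|\le1/10$. We have $0\le S''\le2$. Modulo $M_0$, we require $A''\ge1/2$ outside $[-10R,10R]$ and $S''\ge1/2$ outside $[-11R,11R]$. All this is possible when $M_0$ is large. The choice $A=S=x^2/2$, $\chi=0$ gives a hyperbolic automorphism $f_*$ of the fiber.

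Let $B$ be a high power of a hyperbolic automorphism of $\TT^2$, and take a small square around a fixed point, with sides along the eigendirections. Inside it choose disjoint vertical strips $\Sigma_e$, one for each letter, which are mapped to horizontal strips across the square. Keep the vertical strips away from the vertical sides, and their images away from the horizontal sides. Every itinerary occurs. Two points with the same itinerary for times $|i|\le k$ are exponentially close in $k$. Choose thin neighbourhoods $O_e$ of the $\Sigma_e$, so that each point of $O_e\setminus\Sigma_e$ has its image or its preimage outside $\bigcup O_e$. For $d>2$ take products of $d-1$ copies of all these objects.

Interpolate linearly between the functions $A,S,\chi$ to define fiber maps $f_\xi$. They equal the letter $e$ for $\xi\in\Sigma_e$, and equal $f_*$ outside $\bigcup O_e$. Put $f_0(\xi,z)=(B\xi,f_\xi z)$ and $r_0=10(W+3)$. We take $B$ so strong that the fibration is $r_0$-normally hyperbolic.

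Let $\omega=k\,\omega_{\rm base}+\omega_{\rm fiber}$ for a large integer $k$. Each $f_\xi$ is a composition of fixed linear maps and of time-one maps of periodic Hamiltonians which depend smoothly on $\xi$. Let these Hamiltonians act on the total space. We get a symplectomorphism $f$ which is $O(1/k)$-close to $f_0$ in $C^{r_0}$.

Let $g$ be a symplectomorphism within $1/k$ of $f$ in $C^{r_0}$. By~\cite[Theorems 7.1 and 7.2]{HPS}, the fibration persists as a $g$-invariant family of graphs over the fiber, which $g$ permutes according to $B$. The graphs are bounded in $C^{r_0}$ and are $O(1/k)$ in $C^0$. They depend H\"older continuously on $\xi$ (see~\cite{IN}). By interpolation they are $O(k^{-2/3})$ in $C^{W+3}$. So $\omega$ restricts on them to area forms close to $\omega_{\rm fiber}$, with the same total area.

By Moser's construction, $g$ is conjugate to a skew product $(\xi,z)\mapsto(B\xi,g_\xi z)$. The maps $g_\xi$ preserve area, are H\"older in $\xi$, and are as $C^{W+1}$-close to $f_\xi$ as we wish. Combining the last two facts gives $\vartheta<1$ with the following property. If $\xi$ and $\xi'$ have the same itinerary in the strips for $|i|\le l$, then
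\begin{equation}\label{holder}
\|g_\xi-g_{\xi'}\|_{C^0}\le\varepsilon_1\vartheta^l,
\end{equation}
where $\varepsilon_1\to0$ as $k\to\infty$. We fix a large $k$ and let $\mathcal U$ be the set of these $g$.

A letter of \emph{level} $0$ is a symbol $e$. A letter of level $n+1$ is the word obtained by spelling out the corresponding circuit in letters of level $n$. All circuits have the same first edge and the same last edge. So, for $n\ge1$, the letters of level $n$ have a common prefix and a common suffix, each with at least $2^n$ symbols. An \emph{occurrence} of a letter is a piece of base orbit which reads this suffix, the letter, and this prefix.

We claim that there are charts of every level in which the occurrences form admissible libraries. This holds at level $0$. Suppose that it holds up to level $n$. One renormalization multiplies $C^0$ distances by at most a constant $C(N)$. By \eqref{holder}, two occurrences of a letter of level $n$ are $O(C(N)^n\varepsilon_1\vartheta^{2^n})$-close in $C^0$. For small $\varepsilon_1$, interpolation makes them $\delta^{40}$-close in $C^W$, uniformly in $n$. Proposition~\ref{renorm} then gives level $n+1$.

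\subsection{A Lyapunov inequality at all levels}

Consider two fiber orbits over the same base orbit, along a finite string of consecutive letters of level $n$. For $n\ge1$ we assume that both stay in $|z|\le R$. For $n=0$ we allow any piece of base orbit and work in the universal cover.

A letter is \emph{cold} if both site coordinates have modulus less than $1$, and \emph{hot} otherwise. At level $0$, a time is cold if three conditions hold: the base point lies in some $\Sigma_e$; the two site coordinates lie within $1$ of one multiple of $M_0$; and the two $x$-coordinates lie within $20R$ of one multiple of $M_0$.

Two remarks show that level $0$ can be treated like the other levels. First, between two cold times we have $y=x+O(t)$ and $2x+S'(x)=O(t)$, after a common integer translation. Since $S'$ is monotone, both points lie in $|z|\le R$. Second, at a hot time some divided difference of $A'$ or $S'$ is at least $c$, either at that time or, if $\xi\in O_e\setminus\Sigma_e$, at an adjacent time. So the estimate of Lemma~\ref{convex}(1) holds for the sum over these times. At level $0$ we use only strings which include such adjacent times.

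We need a few more terms.
\begin{itemize}
\item A \emph{good block} is a complete legal block in which both orbits start within $r_*$ of the source. Its letters are cold.
\item A \emph{run} is a maximal string of good blocks. By Lemma~\ref{legal} it is a path in the graph.
\item A complete core in a run is \emph{calm} if $a^2\rho^{D-2}\le(N\varrho)^{D-2}$ at all its edges.
\item A circuit in a run is \emph{deep} if its core and the two neighbouring cores are complete and calm.
\item An \emph{anchor} is a hot letter, a complete cold legal block which is not good, or a complete core which is not calm.
\end{itemize}
We show below that strings of deep circuits are strings of level $n+1$. They therefore have anchors of their own.

\begin{proposition}\label{lyap}
For every such string,
\begin{equation}\label{ineq}
Q_{\rm end}-Q_{\rm start}+\tfrac1{100}\bigl(\Delta x_{\rm start}^2+\Delta x_{\rm end}^2\bigr)\ge\sum c_{n'}|\Delta|^2 .
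\end{equation}
The sum is over the anchors of all levels $n'\ge n$ in the string, and $c_{n'}>0$ depends only on the levels.
\end{proposition}

\begin{proof}
We use induction on the number of letters, for all levels at once.

\emph{Outside the runs.} By Lemma~\ref{legal}, a cold stretch is legal except possibly at its first junction. So it consists of complete syllables and of at most $n_0+1$ further letters at each end. These further letters lose at most $C\eta|\Delta|^2$. They are next to a hot letter or to an end of the string. A hot letter gains $c|\Delta|^2$. So does an end, through the extra term in \eqref{ineq} together with the adjacent term $\Delta y^2$. Cold letters have bounded derivative, so these gains absorb the loss when $\eta$ is small in terms of $n_0$.

The syllables satisfy Lemma~\ref{convex}(2) up to $C\epsilon|\Delta|^2$. In an incomplete block, the gains just described absorb this loss. In a complete block which is not good, the first syllable gains $cr_*^{D-2}|\Delta|^2$ and absorbs it. So the complement of the runs pays for its anchors. Moreover, a term $c\,\Delta x^2$ is left over at each end of each run, with $c$ independent of $N$.

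\emph{Inside a run.} Pass to the scaled coordinates, which divide $Q$ by $\sigma^2\delta$, and ignore the sign change at flips. The argument of Lemma~\ref{convex}(3) applies to the blocks with their gates. For an edge of scaled compliance $\ell$ it gives
\begin{equation}\label{spring}
Q'-Q\ge\frac{(\Delta X'-\Delta X)^2}{2\ell}+\frac{ca^2\rho^{D-2}-\kappa}{\delta}\,\Delta X^2 .
\end{equation}
Here $\kappa=C\varrho^{D-2}$ for the corrector. For the other edges $\kappa=\delta^{16}$, which is harmless.

We call the first terms in \eqref{spring} \emph{springs}. By the Cauchy--Schwarz inequality, springs of total compliance $\ell$ control the square of the variation of $\Delta X$, with coefficient $1/2\ell$. A core has total compliance $\lesssim\delta^{3/5}$. The total compliance between consecutive summits is $2+o(1)$.

The term left at an end of the run is now $ca^2\delta^{-1}\Delta X^2$. Its coefficient is at least $cN^{1/10}$. If the end lies in a core, the coefficient is at least $\delta^{-1/2}$. It then absorbs the loss at the corrector of that core, which is $\lesssim1$.

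A core which is not calm contains a gain with coefficient $c(N\varrho)^{D-2}/\delta$. This absorbs the loss at its corrector and leaves a coefficient which tends to infinity.

Consider a calm core. On the descent from the summit, $ay$ changes by $\lesssim\delta^{4/5}$ at each edge, and it is $O(b)$ at the end. Hence $|y|\le\delta^{1/6}$ on the summit, where also $|X|\le N^{D+3}$. In this region the computation of \eqref{core} applies to the summit as a whole. If $\ell\ge\delta$ is its compliance, its derivative is
\[
\begin{pmatrix}1+O(\delta^{0.9})&\ell(1+o(1))\\ \tilde A''+o(1)&1+O(\delta^{0.9})\end{pmatrix}.
\]
The coefficients of $\tilde A$ differ from those of the potential of the model letter by $o(1)$, since the rest of the core contributes $O(1/M)$. So $\tilde A''\ge-C\eta$. The whole summit therefore satisfies
\[
Q'-Q\ge(\Delta X'-\Delta X)^2/2\ell-C\eta\,\Delta X^2 .
\]

\emph{Deep circuits.} Consider a hub between two calm cores. Send a point of $|z|\le R$ at the hub to the values of $X$ at the near ends of the two summits. This map is within $o(1)$ of an affine map with fixed invertible linear part and translation part $O(N)$. So some orbit through $|z|\le R$ has the same two end values as a given one of our orbits. Summing \eqref{spring} for these two orbits shows that they coincide. Thus strings of deep circuits stay in $|z|\le R$, and they are strings of level $n+1$.

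By induction, a maximal string of deep circuits pays for its anchors. It loses at most $\frac1{100}\Delta X^2+o(1)|\Delta|^2$ at each end, the second term coming from the change of chart. The adjacent springs control $\Delta Y^2$.

It remains to pay for these end losses, and for the losses $C\eta\Delta X^2$ at the calm cores outside deep circuits. Each of them is joined to an end of the run, or to a core which is not calm, by springs outside the deep circuits of total compliance at most $4$. At the far end of these springs the coefficient of $\Delta X^2$ tends to infinity. Each spring serves at most one end of a deep string and two cores. So all the losses are absorbed, with a positive fraction of the gains to spare.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $g\in\mathcal U$.

(1) By Franks' theorem~\cite{Fr}, $g$ is semiconjugate to the hyperbolic automorphism $B\times f_*$. The lift of the semiconjugacy identifies two points exactly when their orbits stay at bounded distance. Two such orbits have the same base orbit. We must show that their difference $\Delta$ in the fiber vanishes.

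Since $\Delta$ is bounded, Proposition~\ref{lyap} at level $0$ shows that the sum over all anchors converges. We claim that $\Delta$ tends to zero along a sequence of times going to $+\infty$. Suppose that the forward orbit has finitely many anchors at each of the levels $0,\dots,n$. Then it eventually consists of letters of level $n+1$. If some level has infinitely many anchors, the claim follows from the convergence of the sum. Otherwise the two orbits lie together in the ball $|z|\le R$ of level $n$ at arbitrarily late times, for every $n$. These balls shrink to points in the original coordinates, and the claim follows again. The same holds in the past.

Apply \eqref{ineq} between such times. The left side tends to zero, so $\Delta=0$ at every anchor. If there is an anchor, the orbits coincide. If there is none, the whole orbit consists of letters of level $n$, for every $n$. Any initial part of a circuit contracts the ball of level $n+1$ into the chart of level $n$, by a factor $O(\sigma^{1/2})$. So again $\Delta=0$.

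(2) A non-hyperbolic periodic point of $g$ has its two central eigenvalues on the unit circle. A perturbation within $\mathcal U$ makes them non-real and of infinite order. The fixed point index of the even iterates of the return map is then $(-1)^{d-1}$. For $B\times f_*$ these indices are all $(-1)^d$. This contradicts (1).

(3) Suppose that $g$ is Anosov. The center bundle is continuous and invariant, and $Dg$ preserves area on it. So it contains an unstable direction at every point, and the norm of $Dg^T$ on it is at least $ce^{\chi T}$ for some $\chi>0$. On the other hand, letters of level $n$ occur, and they have length $T\ge2^n$. Their derivatives are uniformly bounded in the chart of level $n$, hence bounded by $C^n$ in the original coordinates. This is a contradiction.
\end{proof}

\section{The smooth stability conjecture for Hamiltonians - proof of Theorem~\ref{B}}

\begin{proof}[Proof of Theorem~\ref{B}]
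Let $f$ be given by Theorem~\ref{A} on $(\TT^{2d-2},\omega)$. Let $\mathcal E$ be its mapping torus, with circle coordinate $s\in\mathbb R/\mathbb Z$. Give $\mathcal E\times\mathbb R/\mathbb Z$ the integral symplectic form $\omega+ds\wedge dv$, where $v$ is the last coordinate. Put $H=\sin(2\pi v)/2\pi$. On the component $\{v=0\}$ of $H^{-1}(0)$, the Hamiltonian flow is the suspension of $f$.

Let $\tilde H$ be $C^{r_0+1}$-close to $H$, and let $\tilde e$ be close to $0$. The continuation of the energy hypersurface is a graph over $\mathcal E$. The set $\{s=0\}$ is a global section, on which the symplectic form restricts to $\omega$. So the return map lies in $\mathcal U$.

By Theorem~\ref{A}, all closed orbits are hyperbolic and the flow is not Anosov. The return map is conjugate to $B\times f_*$, so the flow is transitive and its closed orbits are dense. Franks' semiconjugacy depends continuously on the map. Hence the return map is conjugate to $f$ by a homeomorphism which depends continuously on $(\tilde H,\tilde e)$ and is the identity at $(H,0)$. Extend it along the orbits, preserving the coordinate $s$. This gives the required orbit equivalence.
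\end{proof}

\end{document}
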